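\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\BB}{{\cal B}}
\newcommand{\GG}{{\cal G}}
\newcommand{\JJ}{{\cal J}}
\newcommand{\KK}{{\cal K}}
\newcommand{\MM}{{\cal M}}
\newcommand{\PP}{{\cal P}}
\newcommand{\TT}{{\cal T}}
\newcommand{\UU}{{\cal U}}
\newcommand{\VV}{{\cal V}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{\,{\textup d}}
\newcommand{\HS}{{\rm HS}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
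\numberwithin{equation}{section}

\begin{document}
\title{Global exact controllability for the Schr\"odinger equation in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\textbf{Abstract.} We consider the Schr\"odinger equation on a smooth bounded planar domain, with an arbitrary smooth potential and one scalar bilinear control. For almost every smooth control potential, we prove global exact controllability in finite time. The controls are Gevrey functions of order less than $2$, and the reachable set is identified exactly. It contains all normalized finite combinations of eigenfunctions. No gap condition is needed. In dimension three or more, the same statement fails for all potentials.}

\tableofcontents

\section{Introduction}

The subject of this paper is the control system
\begin{align}
i\dot z&=-\Delta z+V(x)z+u(t)Q(x)z,\quad x\in D,\label{E:1}\\
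z|_{\partial D}&=0,\label{E:2}\\
z(0,x)&=z_0(x)\label{E:3}
\end{align}
on a bounded connected domain $D\subset\R^m$ with smooth boundary. The potentials $V,Q\in C^\infty(\overline D,\R)$ are fixed, and the control is the real function $u$. We show that for $m=2$, for any $D$ and $V$, and for almost every $Q$, the system is globally exactly controllable in finite time in a dense class of states. In particular, any eigenstate can be steered exactly to any other one.

Let us recall what is known. Ball, Marsden and Slemrod \cite{BMS} showed that exact controllability fails in the Banach spaces on which the control operator is bounded. For $m=1$, Beauchard \cite{B} overcame this obstruction and obtained local exact controllability by a Nash--Moser argument. Beauchard and Laurent \cite{BL} simplified and sharpened her result. Nersesyan \cite{N} proved approximate controllability in higher Sobolev norms in any dimension and deduced global exact controllability for $m=1$; see \cite{MN} for arbitrary $V$. The recent small-time exact results \cite{N26,BDR} are also one-dimensional.

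These exact results solve the linearized problem by means of a gap between the eigenvalues. Beauchard and Laurent \cite[Section~5]{BL} point out that they know no planar domain with such a gap, and ask whether the theory can be extended to other dimensions. For $m\ge2$ one has approximate controllability \cite{CMSB,N,BP}, exact controllability with controls that depend also on $x$ \cite{P,BL2}, and exact controllability in infinite time \cite{NN2}. The authors of \cite{NN2} suggest that it fails in finite time. We know of no published finite-time result with finitely many scalar controls for $m\ge2$, except where a symmetry reduces the problem to one dimension.

For $m=2$ the eigenvalues have finite density, so on a long time interval a control has more degrees of freedom than a state. The difficulty is that the eigenvalues can form large clusters. The resulting small divisors must be controlled along the nonstationary trajectories produced by a Newton scheme, where there is no spectrum to work with. We make no estimate of the distances between eigenvalues. Instead we prove that, for almost every $Q$, each scalar component of the second variation of the endpoint map has a large rank, proportional to the length of the time interval. Then, at each step of the scheme, we add a small random control that lies in the kernel of the truncated linearized operator. It hardly moves the endpoint, but by the rank estimate it makes the linearized operator surjective at the frequencies needed several steps later.

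The idea of moving to a trajectory with a controllable linearization is that of Coron's return method \cite{C}. We also use Moser's iteration with analytic smoothing \cite{M}, the net argument for tall random matrices \cite{LPRT}, and the contact sets of Alexandrov, Bakelman and Pucci \cite{CC}. The passage from the local result to the global one, including the Lyapunov function and the replacement of $V$ by $V+\sigma Q$, is adapted from \cite{N}. The negative result for $m\ge3$ uses the entropy method of \cite{S,NN1}.

Our control time is large, and the states are very regular, as they must be for the controls we use. The method does not decide the question for a prescribed $Q$.

\bigskip\noindent\textbf{Notation}

\medskip\noindent We write $\lag\cdot,\cdot\rag$ and $\|\cdot\|$ for the scalar product (linear in the first argument) and the norm of $L^2(D)$, and $S$ for its unit sphere. The solution of \eqref{E:1}--\eqref{E:3} is $\UU_t(z_0,u)$. The Hilbert--Schmidt norm is $\|\cdot\|_\HS$. For a function of time, $u_\tau=u(\cdot+\tau)$ and $\hat u(\omega)=\int ue^{-i\omega t}\dd t$. It is \emph{Gevrey of order $s$} if $\sup|u^{(l)}|\le C^{l+1}l!^s$ for all $l$.

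The \emph{two-constants theorem} says that a holomorphic function bounded by $M$ in a domain and by $\e\le M$ on a segment in it is bounded by $\e^\omega M^{1-\omega}$, where $\omega$ is the harmonic measure of the segment. On compact subsets, an inequality of the same form follows from a mean square bound on the segment.

Let $m=2$. After rescaling, $\overline D\subset(0,2\pi)^2$. Let $\{\phi_k\}_{k\in\Z^2}$ be the real trigonometric orthonormal basis on this square, and set
$$
\Xi=\sum_k e^{-\log^2(2+|k|)}\xi_k\phi_k,
$$
where the $\xi_k$ are independent standard Gaussian variables. A property holds for \emph{almost every} $Q$ if, for every $Q_0\in C^\infty(\overline D,\R)$, it holds almost surely for $Q=Q_0+\Xi$. The set of such $Q$ is prevalent in the sense of \cite{HSY}, and in particular dense in $C^\infty(\overline D,\R)$.

\section{Main results}

\subsection{Exact controllability}

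For $\sigma\in\R$, let $H_\sigma=-\Delta+V+\sigma Q$ with the Dirichlet condition. Set
$$
A_\sigma=H_\sigma-\min\mathop{\rm spec}H_\sigma,\qquad
G^\theta_\sigma={\cal D}\big(\exp(A_\sigma^\theta)\big),\qquad
\GG=\bigcup_{\theta>1/2}G_0^\theta .
$$
The space $\GG$ does not depend on $Q$ and contains all eigenfunctions of $-\Delta+V$. A control $u\in C_0^\infty((0,T),\R)$ is \emph{admissible} if it is Gevrey of some order $s<2$.

\begin{theorem}\label{T:main}
Let $m=2$ and $V\in C^\infty(\overline D,\R)$. Almost every $Q$ has the following property. For any $\frac12<\theta<\theta'<1$ and any $z_0,z_1\in S\cap G_0^{\theta'}$, there are $T>0$ and a control $u\in C_0^\infty((0,T),\R)$, Gevrey of order $1/\theta$, such that
$$
\UU_T(z_0,u)=z_1 .
$$
The set of states reachable from any $z_0\in S\cap\GG$ by admissible controls is equal to $S\cap\GG$.
\end{theorem}

The dimension cannot be increased.

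\begin{theorem}\label{T:neg}
Let $m\ge3$. For any $V,Q\in C^\infty(\overline D,\R)$ and $z_0\in S\cap\GG$, the set of states reachable from $z_0$ by admissible controls is a proper subset of $S\cap\GG$.
\end{theorem}

Theorem \ref{T:main} is derived from a local result. When $\sigma$ is fixed, we write $A=A_\sigma$. Its eigenvalues are $0=\la_1<\la_2\le\dots$, and $e_k$ are real orthonormal eigenfunctions with $e_1>0$. Up to a phase factor, the control $\sigma+u$ gives the equation
\begin{equation}\label{E:A}
i\dot z=(A+u(t)Q)z .
\end{equation}
For $u\in L^1(\R,\C)$, let $U_u(t)$ be the operator solution of \eqref{E:A} such that $e^{itA}U_u(t)\to{\rm Id}$ as $t\to-\infty$. Set
$$
\Sigma(u)=\lim_{t\to+\infty}e^{itA}U_u(t),\qquad Q_u(t)=U_u(t)^{-1}QU_u(t).
$$
The Dyson series shows that $U_u(t)^{\pm1}$, $\Sigma(u)^{\pm1}$ and $Q_u(t)$ are entire functions of $u\in L^1$ in operator norm, bounded on bounded sets uniformly in $t$. For real $\tau$, uniqueness gives $U_{u_\tau}(t)=U_u(t+\tau)e^{i\tau A}$. Hence
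\begin{equation}\label{E:cov}
\Sigma(u_\tau)=e^{-i\tau A}\Sigma(u)e^{i\tau A},\qquad
Q_{u_\tau}(t)=e^{-i\tau A}Q_u(t+\tau)e^{i\tau A}.
\end{equation}

\begin{condition}\label{C}
The operator $A=A_\sigma$ satisfies:
\begin{enumerate}
\item[(i)] $\lag Qe_1,e_k\rag\ne0$ for every $k\ge1$;
\item[(ii)] $\la_k\ne\la_p-\la_q$ whenever $k\ge2$ and $(p,q)\ne(k,1)$.
\end{enumerate}
\end{condition}

This is the condition of \cite{N}, with the case $k=1$ added in (i). It implies that the spectrum is simple.

\begin{theorem}\label{T:loc}
Let $m=2$. For almost every $Q$ there is $\e_0>0$ with the following property. Let $|\sigma|\le\e_0$, let Condition \ref{C} hold, and let $\frac12<\theta<\theta_1<1$. Then there are $T,\e_1>0$ such that every $y\in S$ with $\|\exp(A^{\theta_1})(y-e_1)\|\le\e_1$ equals $\Sigma(u)e_1$ for some $u\in C_0^\infty((0,T),\R)$ which is Gevrey of order $1/\theta$.
\end{theorem}

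The proof occupies Sections \ref{S:loc} and \ref{S:rank}.

\subsection{Proof of Theorem \ref{T:main}}

We use two lemmas. The first one holds in any dimension.

\begin{lemma}\label{L:gev}
Let $u:\R\to\C$ be Gevrey of order $s>1$, equal to $\sigma_-\in\R$ near $(-\infty,0]$ and to $\sigma_+\in\R$ near $[T,\infty)$. Then $\UU_T(\cdot,u)$ is bounded from $G^\theta_{\sigma_-}$ to $G^\theta_{\sigma_+}$ for $0<\theta<1/s$. For fixed $T$ and $\sigma_\pm$, the bound depends on $u$ only through its Gevrey constant.
\end{lemma}

\begin{proof}
The operator $M(\tau)=\UU_T(\cdot,u_\tau)$ is the image of a Gevrey curve in $L^1(0,T)$ under an entire map, so $\|M^{(l)}(0)\|\le C^{l+1}l!^s$. For small $\tau$ we have $M(\tau)=e^{-i\tau H_{\sigma_+}}M(0)e^{i\tau H_{\sigma_-}}$. Let $X$ be the block of $M(0)$ between the spectral intervals $[q,q+1)$ of $H_{\sigma_-}$ and $[p,p+1)$ of $H_{\sigma_+}$. On such blocks, the map $X\mapsto H_{\sigma_+}X-XH_{\sigma_-}$ differs from multiplication by $p-q$ by a map of norm at most $1$. Thus $(|p-q|-1)_+^l\|X\|\le C^{l+1}l!^s$ for all $l$, whence $\|X\|\le C\exp(-c|p-q|^{1/s})$. The Schur test completes the proof.
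\end{proof}

\begin{lemma}\label{L:gen}
For almost every $Q$, Condition \ref{C} holds for almost every $\sigma\in\R$.
\end{lemma}

\begin{proof}
Let $F$ be real analytic on an open subset of $C(\overline D,\R)$ and nonzero on a dense subset of it. At each zero of $F$, some derivative of finite order along some rational combination $P$ of the $\phi_k$ is nonzero. Hence $\{F=0\}$ is a countable union of Borel sets, each of which meets all lines of some direction $P$ in countable sets. By Fubini's theorem, almost every $Q$ is not a zero of $F$.

Fix $\sigma\ne0$. By \cite[Section 2.3, Step 1]{N}, property (ii) holds for a dense set of smooth $Q$. We apply the above remark to $\prod_{p<q\le n}(\la_p-\la_q)^2$ on the set $\{\la_n<\la_{n+1}\}$, and then to $\la_k-\la_p+\la_q$ on the set where the eigenvalues involved are simple. This gives (ii) for almost every $Q$, and Fubini's theorem exchanges the quantifiers.

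We turn to (i). Let $g_1$ be the ground state of $H_0$, let $E$ be another eigenspace, and let $\Pi$ be the projection onto it. We claim that $\Pi Qg_1$ is a cyclic vector of $\Pi Q|_E$ for almost every $Q$. This is the nonvanishing of a polynomial in $Q$, so one example suffices.

Choose $Q$ such that $\Pi Q|_E$ has the largest possible number of distinct eigenvalues. They are all simple. Indeed, if orthonormal vectors $f,f'$ shared an eigenvalue, a small multiple of $ff'$ added to $Q$ would split it, because eigenfunctions vanish only on null sets. If there were no example, one of the eigenvectors $f=f(Q)$ would satisfy $\lag Qg_1,f\rag=0$ identically near this $Q$. Differentiation in $Q$ gives $f\,(g_1+w)=0$ for some $w\in E$. This is impossible, since $g_1\notin E$.

By Rellich's theorem \cite[Chapter VII]{K}, $H_\sigma$ has an orthonormal eigenbasis that is analytic in $\sigma\in\R$ and diagonalizes the operators $\Pi Q|_E$ at $\sigma=0$. For almost every $Q$, the couplings in (i) along these branches are therefore nonzero at $\sigma=0$; for $k=1$ this is clear. So they vanish only for countably many $\sigma$.
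\end{proof}

We now prove Theorem \ref{T:main}. Take $\sigma$ to which Theorem \ref{T:loc} applies, and fix $\theta<\theta_1<\theta'$ and $1<s<1/\theta'$. A control of Gevrey order $s$ going from $0$ to $\sigma$ takes $z_0$ to a point $z_*\in S\cap G^{\theta'}_\sigma$, by Lemma \ref{L:gev}. From now on we work with \eqref{E:A}.

\medskip\textbf{Step 1.} We show that $z_*$ can be steered arbitrarily close in $G_\sigma^{\theta_1}$ to a multiple of $e_1$, by compactly supported controls of order $s$.

Let $w$ be such a control. By Lemma \ref{L:gev}, $\Sigma(\rho w)$ is holomorphic in $\rho$ as an operator on $G_\sigma^{\theta'}$. Its derivative $Y$ at $\rho=0$ has the entries
$$
Y_{pq}=\lag Ye_q,e_p\rag=-i\lag Qe_q,e_p\rag\,\hat w(\la_q-\la_p).
$$
Replacing $w$ by $w_\tau$, $\tau<0$, replaces $Y$ by $e^{-i\tau A}Ye^{i\tau A}$. By Condition \ref{C}, the almost periodic function $\lag Ye^{i\tau A}z_*,e_1\rag$ is nonzero for a suitable $w$. So we may assume that $\lag z_*,e_1\rag\ne0$. Define
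$$
\VV(z)=\sum_{k\ge2}b_k|\lag z,e_k\rag|^2,\qquad b_k=1+\beta\exp(2\la_k^{\theta'}),
$$
with $\beta>0$ so small that $\VV(z_*)<1$.

The sublevel sets of $\VV$ in $S$ are compact in $G_\sigma^{\theta_1}$. Hence $\VV$ attains its minimum on the closure in $G_\sigma^{\theta_1}$ of the reachable set, at a point $z$ with $\lag z,e_1\rag\ne0$. This closure is invariant under the controlled dynamics, and $\VV$ is invariant under $e^{-itA}$. Thus the derivative of $\VV(\Sigma(\rho w_\tau)z)$ at $\rho=0$ vanishes for all $\tau<0$. It is an almost periodic function of $\tau$. By (ii), its coefficient at $e^{-i\la_k\tau}$, $k\ge2$, is $b_kY_{k1}\lag z,e_1\rag\lag e_k,z\rag$. Choosing $w$ with $\hat w(\la_k)\ne0$ and using (i), we get $\lag z,e_k\rag=0$ for all $k\ge2$.

\medskip\textbf{Step 2.} The neighborhood of $e_1$ in Theorem \ref{T:loc} is invariant under $e^{-iTA}$ and under complex conjugation. So $e_1$ can be steered to each of its points in time $T$ and, by time reversal, each of its points can be steered to $e_1$. Together with Step 1, this takes $z_0$ exactly to a multiple of $e_1$. We do the same for $\bar z_1$ and reverse time.

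It remains to adjust the phase. Small changes of the phase of $e_1$ are possible in time $T$, so all phases can be obtained in one fixed time $nT$. This also absorbs the phase factor between \eqref{E:1} and \eqref{E:A}. The first assertion of the theorem is proved. The second follows from it and from Lemma \ref{L:gev}.

\subsection{Proof of Theorem \ref{T:neg}}

Let ${\cal R}_n$ be the set of states reached in a time $T\le n$ by controls $u\in C_0^\infty((0,T),\R)$ with $|u^{(l)}|\le n^{l+1}l!^2$ for all $l$. The Fourier coefficients of these controls on $[0,n]$ are $O(e^{-c\sqrt{|k|}})$. Also $\UU_T(z_0,u)=e^{i(n-T)H_0}\UU_n(z_0,u)$ is Lipschitz in $(T,u)\in\R\times L^1$, since the points $\UU_n(z_0,u)$ are bounded in $G_0^{1/3}$ by Lemma \ref{L:gev}. Hence ${\cal R}_n$ is covered by $\exp(C_n|\log\e|^3)$ balls of radius $\e$.

Take $\sigma=0$ and consider the random point of $S\cap\GG$
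$$
y=(1-\|w\|^2)^{1/2}e_1+w,\qquad w=c\sum_{k\ge2}x_k\exp(-2\la_k^{2/3})e_k ,
$$
where the $x_k$ are independent and uniform in $[-1,1]$, and $c>0$ is small. By Weyl's law, at least $c'|\log\e|^{3m/4}$ indices satisfy $\exp(-2\la_k^{2/3})\ge\sqrt\e$. So $y$ lies in a given ball of radius $\e$ with probability at most $\exp(-c''|\log\e|^{1+3m/4})$. As $1+3m/4>3$, almost surely $y$ belongs to none of the sets ${\cal R}_n$.

\section{Local exact controllability}\label{S:loc}

\subsection{Proof of Theorem \ref{T:loc}}

Let $E_\La$ be the span of the $e_k$ with $\la_k\le\La$, and let $\Pi_\La$ be the projection onto it. Since $m=2$, we have $\dim E_\La\le C\La$ for $\La\ge1$. Set
$$
L_uv=\int v(t)Q_u(t)e_1\dd t,\qquad f_{u,\phi}(t)=\lag Q_u(t)e_1,\phi\rag .
$$
The derivative of $\Sigma(u)e_1$ in the direction $v$ is $-i\Sigma(u)L_uv$. For real $u$ and $v$, the vector $L_uv$ lies in $\TT=\{d:\lag d,e_1\rag\in\R\}$. We use the norms
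$$
\|z\|_h=\|e^{hA}z\|,\qquad [u]_h=\sup_{|\Im\tau|\le h}\|u_\tau\|_{L^1},\qquad |p|_h=\|e^{h|\omega|}\hat p\|_{L^2}.
$$
In the second one, $\tau\mapsto u_\tau\in L^1$ is required to be continuous in the strip and holomorphic inside it. Analytic continuation of the matrix elements in \eqref{E:cov} gives
\begin{equation}\label{E:shift}
e^{hA}\Sigma(u)=\Sigma(u_{ih})e^{hA},\qquad e^{hA}L_uv=L_{u_{ih}}v_{ih}.
\end{equation}
Only the strip $0\le\Im\tau\le h$ is used here. Consequently, if $[u]_h,[u']_h\le1$, then $\Sigma(u)^{\pm1}$ is bounded for $\|\cdot\|_h$ by a constant independent of $h$, and
\begin{gather}
\|L_uv\|_h\le C[v]_h,\qquad \|L_uv-L_{u'}v\|_h\le C[u-u']_h[v]_h,\label{E:lin}\\
\|\Sigma(u+v)e_1-\Sigma(u)(e_1-iL_uv)\|_h\le C[v]_h^2\quad\text{for }[v]_h\le1.\label{E:quad}
\end{gather}

\medskip\textbf{Step 1. Parameters.} Fix $R$ and an integer $j$ such that
$$
R\big(1-(3/2)^{1-1/\theta}\big)\ge3,\qquad (3/2)^{j-1}\ge100,\qquad (3/2)^{j(1-1/\theta)}\le1/4 .
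$$
We shall choose first a large $\La_0\ge R$ and then a large $T$. Put
$$
N_n=(3/2)^n(T\La_0/R)^\theta,\qquad h_n=TN_n^{1-1/\theta},\qquad \La_n=RN_n/h_n=(3/2)^{n/\theta}\La_0 .
$$
Then $h_n\ge\La_n^{\theta-1}$ and $T\le N_n^2$, and $h_n/T\to0$ uniformly in $n$ as $T\to\infty$. Moreover,
\begin{equation}\label{E:tail}
\|z\|_{h_{n+1}}\le e^{-3N_n}\|z\|_{h_n}\quad\text{for }z\perp E_{\La_n}.
\end{equation}
We write $a\lesssim b$ if $a\le N_n^Cb$, with $C$ independent of $n$ and $T$. For large $T$, such factors are smaller than any given power of $e^{N_n}$, uniformly in $n$.

Take $\chi\in C_0^\infty((0,1),\R)$, Gevrey of order less than $1/\theta_1$ and equal to $1$ on $[0.2,0.8]$. Let $\chi_n$ be the Fourier truncation of $\chi(t/T)$ to $|\omega|\le\La_n$, and set
$$
I=[0.4T,0.6T],\qquad I'=[0.3T,0.7T].
$$
The Fourier transform of $\chi(t/T)$ is $O(T\exp(-|T\omega|^{\theta_1}))$, while $h_n|\omega|\le C|T\omega|^\theta$ for $|\omega|\le\La_{n+1}$. Hence, on the lines $|\Im t|\le2h_n$, the $L^2\cap L^\infty$ norms of $\chi_n$ and $\chi_{n+1}$ are $\lesssim1$, and that of $\chi_{n+1}-\chi_n$ is at most $e^{-10N_n}$. On $[0.2T,0.8T]$ we have $|\chi_n-1|\le\exp(-cN_n^{\theta_1/\theta})$. By the two-constants theorem,
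\begin{equation}\label{E:chi}
|\chi_n-1|\le e^{-10N_n}\quad\text{on }I'+i[-h_n,h_n].
\end{equation}
Note that $[\chi_np]_h\lesssim|p|_h$ for $h\le h_n$, and likewise for $\chi_{n+1}$.

Surjectivity of the linearized operator is measured by
$$
\mm_n(u)=\inf\{\|f_{u_{ih_n},\phi}\|_{L^2(I)}:\ \phi\in E_{\La_n},\ \|\phi\|=1\}.
$$
This function is $C\sqrt T$-Lipschitz on the unit ball of $[\,\cdot\,]_{h_n}$. The next result is established in Subsection \ref{S:pump}.

\begin{proposition}\label{P:pump}
For almost every $Q$ there is $\e_0\in(0,1)$, independent of $\theta$ and $\theta_1$, such that the following holds when $|\sigma|\le\e_0$, $\La_0$ is large, and then $T$ is large. For any $n\ge0$ and any real $u$ with $[u]_{h_n/2}+[\dot u]_{h_n/2}\le\e_0$, there is a real function $q$ satisfying
$$
|q|_{h_n}\le e^{-0.6N_n},\qquad L_u(\chi_nq)\perp E_{\La_{n+j}},\qquad \mm_{n+j}(u+\chi_nq)\ge e^{-0.7N_n}.
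$$
\end{proposition}

Let $y_n=\Pi_{\La_n}y$. Since $\La_n^{\theta_1}/N_n\to\infty$, once $T$ is fixed we can choose $\e_1$ so that
$$
\|y_0-e_1\|_{h_1}\le e^{-N_0},\qquad \|y_{n+1}-y_n\|_{h_n}+\|y-y_n\|\le e^{-2N_n}\quad\text{for all }n.
$$
Starting from $p_0=0$, we construct real functions $p_n$ such that the controls $u_n=\chi_np_n$ have the following properties.
\begin{enumerate}
\item[$(a_n)$] $\|\Sigma(u_n)e_1-y_n\|_{h_{n+1}}\le e^{-N_n}$.
\item[$(b_n)$] $|p_{l+1}-p_l|_{h_{l+1}}+[u_{l+1}-u_l]_{h_{l+1}}\le e^{-N_l/2}$ for $l<n$.
\item[$(c_n)$] For any $d\in\TT$ with $\|d\|_{h_n}\le1$, there is a real $p$ such that
$$
|p|_{h_n}\le e^{N_n/20},\qquad \|L_{u_n}(\chi_np)-d\|_{h_{n+1}}\le e^{-N_n/2}.
$$
\end{enumerate}

For $n=0$, only $(c_0)$ needs a proof. Take $p=\chi_0\sum_{\la_k\le\La_0}\Re(c_ke^{-i\la_kt})$. Then
$$
\lag L_0(\chi_0p),e_l\rag=\lag Qe_1,e_l\rag\sum_k\int\chi_0^2\Re(c_ke^{-i\la_kt})e^{i\la_lt}\dd t,
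$$
which vanishes for $\la_l>3\La_0$. By Condition \ref{C}, we can choose $|c_k|\lesssim|\lag d,e_k\rag|$ so that the nonoscillating terms give $\Pi_{\La_0}d$. Then $|p|_{h_0}\lesssim1$. The remaining terms involve finitely many nonzero frequencies, independent of $T$. They are therefore $O(\exp(-cT^{\theta_1}))$, which is smaller than any power of $e^{-N_0}$. Now \eqref{E:tail} gives $(c_0)$.

\medskip\textbf{Step 2. The random correction.} Assume $(a_n)$--$(c_n)$. By $(b_n)$ and Cauchy's inequality, Proposition \ref{P:pump} applies to $u_n$ when $T$ is large. Let $q_n$ be the function it provides, and put $\tilde u_n=u_n+\chi_nq_n$. From \eqref{E:quad} and \eqref{E:tail} we get
\begin{equation}\label{E:err}
\|\Sigma(\tilde u_n)e_1-y_n\|_{h_{n+1}}\le2e^{-N_n}.
\end{equation}
We claim that
\begin{equation}\label{E:margin}
\mm_{n+1}(\tilde u_n)\ge e^{-N_n/100}.
\end{equation}
If $n+1<j$, then $\mm_{n+1}(0)$ is bounded below independently of large $T$, by Condition~\ref{C}. Since $[\tilde u_n]_{h_n}\lesssim e^{-N_0/2}$, the claim follows. Otherwise, put $l=n+1-j$, so that $\mm_{n+1}(\tilde u_l)\ge e^{-0.7N_l}$. The later random corrections, and the Newton corrections \eqref{E:corr} of the previous stages, give $[\tilde u_n-\tilde u_l]_{h_n}\le e^{-0.8N_l}$. Hence $\mm_{n+1}(\tilde u_n)\ge e^{-N_l}\ge e^{-N_n/100}$.

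\medskip\textbf{Step 3. The linearized problem.} Write $u=\tilde u_n$, $h=h_{n+1}$, $\La=\La_{n+1}$, and $\kappa=(\chi_{n+1})_{ih}$. Let $d\in\TT$ and $\|d\|_h\le1$. By \eqref{E:margin}, \eqref{E:chi} and duality, there is a complex $g\in L^2(I)$ such that
$$
\Pi_\La L_{u_{ih}}(\kappa g)=\Pi_\La e^{hA}d,\qquad \|g\|_{L^2}\le2e^{N_n/100}.
$$
We must convert $g$ into a real control. Write $g(t)=\int\tilde g(\omega)e^{-i\omega t}\dd\omega$ and set, for real $t$,
$$
p(t)=2\Re\int_0^\infty\tilde g(\omega)e^{-h\omega}e^{-i\omega t}\dd\omega .
$$
Then $|p|_h\le C\|g\|_{L^2}$. The function $b=p_{ih}-g$ contains only exponentials $e^{i\omega t}$ with $\omega\ge0$. So it lies in the Hardy space of the upper half-plane, with norm at most $C\|g\|_{L^2}$. By \eqref{E:shift}, $d-L_u(\chi_{n+1}p)=d'+d''$, where
$$
d'=-e^{-hA}L_{u_{ih}}(\kappa b),\qquad d''=d-e^{-hA}L_{u_{ih}}(\kappa g).
$$
Here $d''\perp E_\La$ and $\|d''\|_h\lesssim e^{N_n/100}$. In particular, $d'\in\TT$. A further shift by $i(h_n-h)$ in \eqref{E:shift} shows that $d'$ is more regular than $d$:
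$$
\|d'\|_{h_n}\lesssim e^{N_n/100}.
$$
Therefore $(c_n)$ applies to $d'$. Using \eqref{E:lin} to pass from $u_n,\chi_n$ to $u,\chi_{n+1}$, we find a real $p'$ with
$$
|p'|_{h_n}\lesssim e^{0.06N_n},\qquad \|d'-L_u(\chi_{n+1}p')\|_h\lesssim e^{-0.49N_n}.
$$
The last residual belongs to $\TT$ and has norm at most $1/2$. We repeat the construction with it in place of $d$ and sum the geometric series. The total residual is the sum of the terms $d''$, to which \eqref{E:tail} applies. We obtain a real $p$ such that
\begin{equation}\label{E:inv}
|p|_{h_{n+1}}\le e^{N_{n+1}/20},\qquad \|L_{\tilde u_n}(\chi_{n+1}p)-d\|_{h_{n+2}}\le e^{-2N_{n+1}}.
\end{equation}

\medskip\textbf{Step 4. The Newton correction.} Let $z=\Sigma(\tilde u_n)^{-1}y_n$. By \eqref{E:err}, $\|z-e_1\|_{h_{n+1}}\le Ce^{-N_n}$. Since $\|z\|=\|y_n\|$, we have $\Re\lag z-e_1,e_1\rag=O(e^{-2N_n})$. Thus $i(z-e_1)$ differs from a vector $d\in\TT$ by $O(e^{-2N_n})e_1$. Let $p$ correspond to this $d$ as in \eqref{E:inv}, by homogeneity, and put $p_{n+1}=p_n+q_n+p$. Then
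\begin{equation}\label{E:corr}
|p|_{h_{n+1}}+[u_{n+1}-\tilde u_n]_{h_{n+1}}\le e^{-0.9N_n}=e^{-0.6N_{n+1}}.
\end{equation}
This gives $(b_{n+1})$. Together with \eqref{E:inv} and \eqref{E:lin} it gives $(c_{n+1})$. By \eqref{E:quad}, the new error is at most $Ce^{-1.8N_n}\le e^{-N_{n+1}}$, which is $(a_{n+1})$.

By Young's inequality, $c|\omega|^\theta\le h_{n+1}|\omega|+N_n/4$ with $c>0$ independent of $n$. So $(b_n)$ implies that $p_n$ converges in $L^2$ to a function $p_\infty$ with $e^{c|\omega|^\theta}\hat p_\infty\in L^2$. The controls $u_n$ converge in $L^1$ to $u=\chi(t/T)p_\infty$. This control is supported in $(0,T)$ and Gevrey of order $1/\theta$, and $\Sigma(u)e_1=y$ by $(a_n)$.

\subsection{Proof of Proposition \ref{P:pump}}\label{S:pump}

The derivative of $f_{u,\phi}$ with respect to $u$ is the Volterra operator
$$
\KK v(t)=\int_{-\infty}^tK(t,s)v(s)\dd s,\qquad K(t,s)=-i\lag[Q_u(t),Q_u(s)]e_1,\phi\rag .
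$$
We study it for complex $u$, under the hypotheses
\begin{equation}\label{E:H}
|\sigma|\le\e_0,\quad h\ge\La^{\theta-1},\quad [u]_h+[\dot u]_h\le\e_0,\quad \phi\in E_\La,\quad\|\phi\|=1 .
\end{equation}
The following estimate is proved in Section \ref{S:rank}.

\begin{theorem}\label{T:rank}
For almost every $Q$ there is $\e_0\in(0,1)$ such that, for any $\theta\in(\frac12,1)$ and $\e\in(0,1)$, there are $c,\La_*>0$ with the following property. Assume \eqref{E:H} with $\La\ge\La_*$, put $N=h\La$, and let $I$ be an interval with $10^3h\le|I|\le N^2$. Then there are $k\ge c|I|\La$ and a linear map $x\mapsto v^x$ from $\C^k$ to entire functions such that
$$
|v^x(s+i\tau)|\le e^{\e N-c\La\mathop{\rm dist}(s,I)}|x|\quad\text{for }|\tau|\le h,\qquad
\|\KK v^x\|_{L^2(I)}\ge e^{-\e N}|x| .
$$
\end{theorem}

Put $h=h_{n+j}$, $\La=\La_{n+j}$ and $N=h\La$. Let $\BB$ be the Fourier truncation to $|\omega|\le B:=N_n/(100h_n)$. The number $\e=Bh/(4N)$ is independent of $n$, $\La_0$ and $T$, and $4\e N\le N_n/100$. Take $\La_0\ge\La_*$. As $2h\le h_n/2$, Theorem \ref{T:rank} applies to the control $u_{ih}$ and any unit vector $\phi\in E_\La$. For the corresponding $\KK$, define
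$$
\MM_\phi:L^2(I')\to L^2(I),\qquad \MM_\phi\xi=\KK\big((\chi_n\BB\xi)_{ih}\big).
$$

Let $v=v^x$ with $|x|=1$, and let $\xi$ be the restriction of $v_{-ih}$ to $I'$. Then $\|\xi\|_{L^2}\lesssim e^{\e N}$, and
$$
\|(\chi_n\BB\xi)_{ih}-v\|_{L^1}\lesssim e^{-3\e N}.
$$
Indeed, $\|v-\BB v\|_{L^2}\le e^{-Bh}|v|_h\lesssim e^{-3\e N}$. The part of $v$ outside $I'$ carries the factor $e^{-c\La T/10}$, which is smaller than any power of $e^{-N}$ for large $T$. On $I'$ we use \eqref{E:chi}.

It follows that $\|\MM_\phi\xi\|\ge2e^{-N_n/100}\|\xi\|$ on a complex subspace of dimension $k$. Hence the restriction of $\MM_\phi$ to real functions, viewed as a real linear map, has $k$ singular values not smaller than $e^{-N_n/100}$. The subspace
$$
{\cal N}=\{\xi\in L^2(I',\R):\ L_u(\chi_n\BB\xi)\perp E_\La\}
$$
does not depend on $\phi$ and has codimension at most $C\La$. Since $k\ge cT\La/5$, at least $k/2$ of these singular values remain on $\cal N$ when $T$ is large.

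Let $\xi$ be the white noise on $\cal N$, and put $q=e^{-0.62N_n}\BB\xi$. As a map from $L^2(I')$ to the space with norm $|\cdot|_{h_n}$, the operator $\BB$ has Hilbert--Schmidt norm $\lesssim e^{N_n/100}$. So $|q|_{h_n}\le e^{-0.6N_n}$ with probability at least $1/2$. For a fixed $\phi$, the bound on the singular values gives
$$
{\mathbb P}\big\{\|f_{u_{ih},\phi}+e^{-0.62N_n}\MM_\phi\xi\|_{L^2(I)}\le e^{-0.69N_n}\big\}\le e^{-0.03kN_n}.
$$
The unit sphere of $E_\La$ has an $e^{-N_n}$-net with at most $e^{C\La N_n}$ points. For large $T$, there is thus a realization with $|q|_{h_n}\le e^{-0.6N_n}$ for which the above event fails at every point of the net. The error due to the net and the Taylor remainder of $f$ are both $\lesssim e^{-N_n}$. Hence $\mm_{n+j}(u+\chi_nq)\ge e^{-0.7N_n}$, and Proposition \ref{P:pump} is proved.

\section{Rank of the second variation}\label{S:rank}

\subsection{Proof of Theorem \ref{T:rank}}

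By \eqref{E:cov},
$$
K(t,t-r)=-i\lag e^{itA}\Pi_\La[Q_{u_t}(0),Q_{u_t}(-r)]e_1,\phi\rag .
$$
Therefore the symbol
$$
a(t,\gamma)=\int_0^\infty K(t,t-r)e^{-\gamma r}\dd r
$$
is holomorphic for $|\Im t|<h$, $\Re\gamma>0$, and
\begin{equation}\label{E:a}
|a(t,\gamma)|\le Ce^{\La|\Im t|}/\Re\gamma .
\end{equation}
The operator $\KK$ maps $e^{\gamma s}$ to $Z(t,\gamma):=e^{\gamma t}a(t,\gamma)$. We need two results. The first one, proved in Subsection \ref{S:symbol}, says that the symbol is not too small.

\begin{proposition}\label{P:symbol}
For almost every $Q$ there is $\e_0\in(0,1)$ such that, for any $\theta\in(\frac12,1)$, there are $\theta_*<\theta$ and $\La_*$ with the following property. If \eqref{E:H} holds for an integer $\La\ge\La_*$, then for any $t_0\in\R$
$$
\max\{|a(t,\gamma)|:\ t\in\R,\ |t-t_0|\le\La^{-1/2},\ \La\le\gamma\le2\La\}\ge\exp(-\La^{\theta_*}).
$$
\end{proposition}

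The second one turns a single value of the symbol into a bound on the rank.

\begin{lemma}\label{L:rank}
There are absolute constants $\kappa\ge4$ and $C,c>0$ with the following property. Let $n\ge1$, and let $b$ be holomorphic in the ball $\{|w|<20\}\subset\C^2$, with $|b|\le e^n$ and $|b(0)|\ge e^{-n}$. Then there are at least $cn$ points $(x_p,y_p)$ in $\{|w|\le3\}$ such that the matrix $\big(b(x_p,y_q)e^{\kappa nx_py_q}\big)$ has an inverse of norm at most $e^{Cn}$.
\end{lemma}

\begin{proof}
The function $F=n^{-1}\log|b|$ is subharmonic in $\R^4$. For $|w_0|\le1$, the maximum of $F(w)-|w-w_0|^2$ over $|w|\le19$ is at least $-2$. So it is attained at points where $|w-w_0|\le\sqrt3$ and $F\ge-2$. Let $\Gamma$ be the compact set of all these points. If $w\in\Gamma$ and $l$ is the tangent affine function of $F$ at $w$, then
\begin{equation}\label{E:contact}
F\le l+|\cdot-w|^2\quad\text{on the ball of radius }19.
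\end{equation}

We claim that $\nabla F$ is $C$-Lipschitz on $\Gamma$. Let $w'\in\Gamma$ have the tangent function $l'$, and put $r=|w-w'|$. By \eqref{E:contact}, $(l'-l)(w')\le r^2$. Hence $l'-l\le r^2-r|\nabla l'-\nabla l|/2$ on a fixed proportion of the ball $B(w,2r)$. On this ball, $F\le\min(l,l')+9r^2$, and the mean of $F-l$ is nonnegative. Thus $|\nabla l'-\nabla l|\le Cr$.

The Lipschitz map $w\mapsto w-\nabla F(w)/2$ sends $\Gamma$ onto the unit ball, so $\Gamma$ has volume at least $c$. Put $\beta=n^{-1}\partial_yb/b$. For a large $\kappa$, the map
$$
(x,y)\mapsto(x+\beta(x,y)/\kappa-\bar y,\ y)
$$
is bounded and bi-Lipschitz on $\Gamma$, with absolute constants. By Fubini's theorem, its first component takes some value $\zeta$ over a set of points $y$ of area at least $c$. For any fixed $C_0$, we thus find at least $c(C_0)n$ points $(x_p,y_p)\in\Gamma$ with
$$
x_p+\beta(x_p,y_p)/\kappa=\zeta+\bar y_p,\qquad |y_p-y_q|\ge C_0/\sqrt n\quad(p\ne q).
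$$
Set
$$
W_{pq}=b(x_p,y_q)\exp\big(\kappa n(x_py_q-\zeta y_q-|y_q|^2/2)\big).
$$
Then \eqref{E:contact} gives $|W_{pq}|\le|W_{pp}|\exp(-(\kappa/2-1)n|y_p-y_q|^2)$. For large $C_0$, the Schur test shows that $(W_{pq}/W_{pp})$ is within $1/2$ of the identity. All the row and column factors used have moduli between $e^{-Cn}$ and $e^{Cn}$.
\end{proof}

We now prove Theorem \ref{T:rank}. Put $\eta=\e/14$. Let $n=\eta'N$, where $\eta'\in(0,1)$ will depend only on $\eta$, and let $\ell=n/(40\La)\le h/40$. Since $N\ge\La^\theta$, the numbers $\La$, $|I|$ and $h^{\pm1}$ are at most $N^2$. For large $\La_*$, any fixed power of $N$ is less than $e^n$.

\medskip\textbf{Step 1. One short interval.} Fix $t_0$ and apply Proposition \ref{P:symbol} with $\La$ replaced by $\lceil10^3\kappa\La\rceil$. We get a point $(t_*,\gamma_*)$ with $|t_*-t_0|\le h$ and $|a(t_*,\gamma_*)|\ge e^{-n}$. Take $t_*$ as the origin of time. By \eqref{E:a}, Lemma \ref{L:rank} applies to
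$$
b(x,y)=a(\ell x,\gamma_*+40\kappa\La y).
$$
In these variables $Z=e^{\gamma_*\ell x}e^{\kappa nxy}b$. So there are $k_0\ge cn$ complex points $(t_p,\gamma_p)$ such that the matrix $(Z(t_p,\gamma_q))$ has an inverse of norm at most $e^{Cn}$.

Let $s$ be the $k_0$-th singular value of the operator from $L^2(\eta\La,2\eta\La)$ to $L^2(-\ell,\ell)$ with kernel $Z$. We claim that
\begin{equation}\label{E:s}
s\ge e^{-C_\eta n},
\end{equation}
with $C_\eta\ge1$ independent of $\eta'$. We may assume that $s\le1$. Note that $|Z|\le e^{Cn}$ for $|t|\le20\ell$, $\Re\gamma\ge\eta\La/2$, $|\gamma|\le3000\kappa\La$. In the variables $t/\ell$ and $\gamma/\La$, this region is fixed.

There is a subspace $F\subset L^2(-\ell,\ell)$ of dimension $k_0-1$ such that, for any unit vector $f\perp F$, the function $\gamma\mapsto\lag Z(\cdot,\gamma),f\rag$ has norm at most $s$ in $L^2(\eta\La,2\eta\La)$. By the two-constants theorem in $\gamma$, each $Z(\cdot,\gamma_q)$ is within $s^{c}e^{Cn}$ of $F$. Hence some combination of these $k_0$ functions, with a unit vector of coefficients, has norm at most $s^ce^{Cn}$. By the two-constants theorem in $t$, its values at the points $t_p$ are at most $s^{c'}e^{Cn}$. Comparison with the bound on the inverse matrix gives \eqref{E:s}.

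We now fix $\eta'=\eta/(2C_\eta+4)$.

\medskip\textbf{Step 2. Localization.} Let $\nu=\eta N/h^2$, and put
$$
\Theta(s)=\sqrt{\nu/\pi}\int_0^\infty e^{-\nu(s+r-2h)^2}\dd r .
$$
This function is entire. For real $s\le h$ we have $0\le1-\Theta(s)\le e^{-\eta N}$, and in general $|\Theta(s+i\tau)|\le\exp(\nu\tau^2-\nu(s-2h)_+^2)$. So for $\eta\La\le\gamma\le2\eta\La$ and $|\tau|\le h$,
\begin{equation}\label{E:v}
|e^{\gamma(s+i\tau)}\Theta(s+i\tau)|\le e^{10\eta N-\eta\La|s|}.
\end{equation}
Replacing the inputs $e^{\gamma s}$ by $e^{\gamma s}\Theta(s)$ changes the operator of Step 1 by at most $e^{2n-\eta N}$ in norm. By \eqref{E:s}, the operator
$$
g\mapsto\KK\Big(\Theta(s)\int_{\eta\La}^{2\eta\La}g(\gamma)e^{\gamma s}\dd\gamma\Big)\Big|_{(-\ell,\ell)}
$$
is bounded below by $e^{-\eta N}$ on a subspace of dimension $k_0$.

\medskip\textbf{Step 3. Many intervals.} Carry out this construction at points $t_0\in I$ spaced by $100h$ and at distance at least $2h$ from the ends of $I$. There are at least $|I|/(200h)$ of them. The direct sum of the input subspaces has dimension $k_1\ge c\eta'|I|\La$.

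On each short interval, project the total output onto the image of the input subspace attached to that interval. We obtain a square block matrix of size $k_1$. By \eqref{E:v}, the blocks that describe the action of later inputs on earlier intervals have total norm at most $e^{-80\eta N}$. Without them the matrix is block triangular, its norm is at most $e^{11\eta N}$, and its determinant has modulus at least $e^{-\eta Nk_1}$. So at least half of its singular values are not smaller than $e^{-13\eta N}$.

The full matrix is therefore bounded below by $e^{-14\eta N}$ on a subspace of dimension $k\ge k_1/2$. Identify this subspace isometrically with $\C^k$, and let $v^x$ be the sum of the corresponding inputs. Together with \eqref{E:v}, this proves Theorem \ref{T:rank}.

\subsection{Proof of Proposition \ref{P:symbol}}\label{S:symbol}

It suffices to work on the event $\|Q\|_\infty\le\rho$ for a fixed integer $\rho$. The constant $\e_0$ will depend only on $D$, $V$ and $\rho$. By \eqref{E:cov}, we may take $t_0=0$. Choose a rational $\alpha>0$ with $\frac12+12\alpha\le\theta$, and set
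$$
L=\La^{1/2+\alpha},\qquad J=\La^{1/2+2\alpha},\qquad \JJ=\Z\cap[J,4J],\qquad \delta=e^{-\log^2\La}.
$$
Throughout, $\La$ is large.

From now on, spectral localization refers to the operator $A_0$, which does not depend on $Q$. Let $\nu_k$ be its eigenvalues and $g_k$ its real orthonormal eigenfunctions, with $g_1>0$. We have
\begin{equation}\label{E:cluster}
\sum_{|\sqrt{\nu_k}-r|\le1}g_k(x)^2\le Cr,\qquad x\in D,\ r\ge1 .
\end{equation}
For the Dirichlet Laplacian on a smooth planar domain, this is a theorem of Sogge \cite[Theorem 1.1]{So}. Summing over its clusters gives
$$
\|f\|_\infty\le Cr^{-1/2}\|(-\Delta-r^2+ir)f\|,
$$
and this inequality, applied to a cluster of $A_0$, gives \eqref{E:cluster}. In particular, for $0\le\mu\le4\La$, the spectral subspace of the window $[\mu-L,\mu+L]$ has dimension at most $CL$, and $\|f\|_\infty\le C\sqrt L\|f\|$ on it.

Fix an even function $\varrho\ge0$, Gevrey of order $2$ and supported in $[-\frac14,\frac14]$, with $\int\varrho=1$ and $\hat\varrho\ge0$. Put
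$$
R_j=\hat\varrho(A_0/J-j)\ge0 .
$$
Let $\PP$ be the Euclidean space of real trigonometric polynomials with frequencies $|k|\le C_1J$. For a real function $\varphi$, let $M_j$ be the symmetric form on $\PP$ such that
$$
M_j(P,P)=\lag R_j(Pg_1),P\varphi\rag .
$$
For $\eta\in\R^\JJ$, write $M_\eta=\sum\eta_jM_j$. The next lemma is proved in Subsection \ref{S:HS}.

\begin{lemma}\label{L:HS}
There are constants $C_1,C,c>0$, depending only on $D$ and $V$, such that for any real unit vector $\varphi$ with spectrum in $[0,5\La]$
$$
\sum_{j\in\JJ}\|M_j\|_\HS^2\ge cJ^2,\qquad \|M_\eta\|_\HS^2\le CJ|\eta|^2,\qquad \|M_\eta\|\le C\|\varphi\|_\infty\max_j|\eta_j| .
$$
\end{lemma}

The plan is to extract from $K$ about $J$ numbers that depend on only $O(L)$ parameters besides $Q$. As $J\gg L$, for a random $Q$ they cannot all be small.

\medskip\textbf{Step 1. Localization in time.} Call a function of $\tau$ \emph{slow} if its derivatives of order $l\le l_*:=\lceil\log^2\La\rceil$ are bounded by $C(\La^{1/2}\log^C\La)^l$. Products of slow functions are slow. By the Fa\`a di Bruno formula, so are the images of slow curves in $L^1$ under our entire maps.

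Let $\tilde u(t)=(\sigma+u(t))\varrho_0(\sqrt\La\,t)$, where $\varrho_0$ is a fixed cutoff of Gevrey order $2$, equal to $1$ on $[-2,2]$. The curves $u_\tau$ and $\tilde u_\tau$ are slow, and $\|\tilde u\|_{W^{1,1}}\le C\e_0$. Define $\tilde U_{\tilde u}$ and $\tilde Q=\tilde Q_{\tilde u}$ like $U_u$ and $Q_u$, but with $A_0$ in place of $A$. We have $A=A_0+\sigma Q-c_\sigma$, where $|c_\sigma|\le\rho\e_0$. So the two evolutions agree near $t=0$ up to a phase and a constant operator. Namely, put
$$
W(\tau)=\tilde U_{\tilde u_\tau}(0)^{-1}U_{u_\tau}(0),\qquad \zeta=W(0)e_1,\qquad \psi=(W(0)^{-1})^*\phi .
$$
Then for $|t|,|s|,|\tau|\le2\La^{-1/2}$
$$
K(t,s)=-i\lag[\tilde Q(t),\tilde Q(s)]\zeta,\psi\rag,\qquad
W(\tau)=e^{-i\tau(A_0-c_\sigma)}W(0)e^{i\tau A}.
$$
The functions $W^{\pm1}$ are slow. Both $W^{\pm1}-{\rm Id}$ and its first derivative are $O(\e_0)$, and $\|e_1-g_1\|\le C\e_0$. For small $\e_0$, it follows that $e^{-i\tau A_0}\zeta$ is slow and
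\begin{equation}\label{E:data}
\|(1+A_0)(\zeta-g_1)\|\le C\e_0,\qquad |\|\psi\|-1|\le C\e_0,\qquad \|A_0\psi\|\le2\La .
\end{equation}

\medskip\textbf{Step 2. Localization in frequency.} For an integer $\mu\in[0,4\La]$, let $\Pi^\mu$ be the spectral projection onto $[\mu-L,\mu+L]$, and put
$$
\psi^\mu=\hat\varrho\big((A_0-\mu)/\sqrt\La\big)\Pi^\mu\psi .
$$
By \eqref{E:data}, $\sum_\mu\|\psi^\mu\|^2\ge c\sqrt\La$, whereas $\sum_\mu\|\Pi^\mu\psi\|^2\le CL$. Hence we can choose $\mu$ such that
\begin{equation}\label{E:mu}
\|\psi^\mu\|^2\ge c\La^{-\alpha}\|\Pi^\mu\psi\|^2+c\La^{-1/2}.
\end{equation}
For $j\in\JJ$, define
\begin{gather*}
\Phi_j(t,s)=\sqrt\La\,\varrho(\sqrt\La\,t)e^{-i\mu t}\cdot J\varrho(J(t-s))e^{ijJ(t-s)},\\
X_j=\Re\iint\Phi_j(t,s)\lag[\tilde Q(t),\tilde Q(s)]\zeta,\psi\rag\dd t\dd s .
\end{gather*}
By \eqref{E:cov}, $[\tilde Q(t),\tilde Q(t-r)]\zeta$ is $e^{itA_0}$ applied to a slow function of $t$, uniformly in $r$. Integrating $l_*$ times by parts in $t$, we see that replacing $\psi$ by $\Pi^\mu\psi$ changes the double integral by $O(\La^{-\alpha l_*/2})=O(\delta^4)$. Since $e^{-i\tau A_0}\zeta$ is slow, the same is true when $\zeta$ is replaced by $\Pi^0\zeta$.

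We make these replacements. By \eqref{E:mu}, we can then multiply $\psi$ by a real or purely imaginary number of modulus at most $\La$ so that the data $(\mu,\tilde u,\zeta,\psi)$ belong to the following family $\cal F$:
\begin{itemize}
\item $\tilde u=(\sigma+u)\varrho_0(\sqrt\La\,\cdot)$, where $\sigma+u$ is holomorphic and bounded by $2$ in the disc $|t|<\La^{-1/2+12\alpha}$;
\item $\zeta=\Pi^0\zeta$ and $\|(1+A_0)(\zeta-g_1)\|\le C\e_0$;
\item $\psi=\Pi^\mu\psi$, $\|\psi\|\le\La^\alpha$, $\|\psi^\mu\|\le2$, and $\varphi:=\Re\psi^\mu$ has norm $1$.
\end{itemize}
This family does not depend on $Q$. In Steps 3 and 4 we prove that almost surely, for all large $\La$, the vector $X=(X_j)_{j\in\JJ}$ satisfies
\begin{equation}\label{E:X}
|X|\ge\delta^2/2\quad\text{for all data in }{\cal F}.
\end{equation}

\medskip\textbf{Step 3. The quadratic part.} Fix the data, and regard $X$ as a function of $Q$. The coefficients of $\Xi$ with $|k|\le C_1J$ have standard deviation at least $\delta$. So $Q$ has the law of $Q'+\delta P$, where $P$ is a standard Gaussian vector in $\PP$, independent of $Q'$. Outside an event of probability $e^{-\La}$, we have $\|P\|_\infty\le\La^2$. Condition on $Q'$, with $\|Q'\|_\infty\le\rho+1$. By Taylor's formula,
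\begin{equation}\label{E:Taylor}
X_j=\delta^2B_j(P,P)+(\text{an affine function of }P)+O(\La^7\delta^3),
\end{equation}
where the $B_j$ are real symmetric forms. We claim that
\begin{equation}\label{E:BM}
\sum_{j\in\JJ}\|B_j-M_j\|_\HS^2\le(C\e_0^2+o(1))J^2 .
\end{equation}

We use two elementary facts. First, for $\|Y\|\le1$, the form $(P,P')\mapsto\lag PYP'f,g\rag$ has Hilbert--Schmidt norm at most
\begin{equation}\label{E:three}
C\min\{J\|f\|_\infty\|g\|,\ J\|f\|\|g\|_\infty,\ J^2\|f\|\|g\|\},
\end{equation}
by Bessel's inequality and the boundedness of the $\phi_k$. Second, for any function $F$ with values in a Hilbert space,
\begin{equation}\label{E:Bessel}
\sum_j\Big\|\int J\varrho(Jr)e^{ijJr}F(r)\dd r\Big\|^2\le C\sup_r\|F(r)\|^2 .
\end{equation}

Expand $\lag[\tilde Q(t),\tilde Q(s)]\zeta,\psi\rag$ in the Dyson series, noting that $\|\tilde u\|_{L^1}\le C\La^{-1/2}$, and take the part quadratic in $P$. By the last bound in \eqref{E:three}, the terms of order at least two in $\tilde u$ have total norm $O(\La^{\alpha-1}J^2)=o(J)$.

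A term of order one contains three multiplication operators, two of which are $P$. Thus one factor $P$ acts directly on a free solution $e^{-it'A_0}\zeta$ or $e^{-it'A_0}\psi$. By \eqref{E:three} and \eqref{E:cluster}, these terms have norm $O(\La^{\alpha-1/2}\sqrt L\,J)=o(J)$.

With $r=t-s$, the terms of order zero are
$$
\lag Pe^{-irA_0}Pe^{-isA_0}\zeta,e^{-itA_0}\psi\rag-\lag Pe^{irA_0}Pe^{-itA_0}\zeta,e^{irA_0}e^{-itA_0}\psi\rag .
$$
In the second one, expand $\psi$ in eigenfunctions. Integration in $r$ produces the operators $\hat\varrho((A_0-\nu_k)/J+j)$ with $\nu_k\le5\La$. Their norms are smaller than any power of $1/\La$, because $j\ge J\gg\La/J$.

In the first one, replace $e^{-isA_0}\zeta$ by $\zeta$. The error has norm $O(\La^{\alpha-1/2}\sqrt L\,J)=o(J)$. Integration in $t$ then turns $e^{-itA_0}\psi$ into $\psi^\mu$. Next replace $\zeta$ by $g_1$. As $\|\zeta-g_1\|_\infty\le C\e_0$, this error has norm at most $C\e_0J$. Integrating in $r$ and taking the real part, we get $M_j$. Now \eqref{E:Bessel} gives \eqref{E:BM}.

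\medskip\textbf{Step 4. The probability of a small ball.} By Lemma \ref{L:HS}, the quadratic form $\eta\mapsto\|M_\eta\|_\HS^2$ has trace at least $cJ^2$ and norm at most $CJ$. So it is at least $c_1J|\eta|^2$ on a subspace of dimension at least $2c_1J$, for some $c_1>0$. Inequality \eqref{E:BM} bounds the trace of the form $\|B_\eta-M_\eta\|_\HS^2$, where $B_\eta=\sum\eta_jB_j$. Fixing $\e_0$ small enough, we find a subspace $F\subset\R^\JJ$ of dimension at least $c_1J$ on which
$$
\|M_\eta\|_\HS^2\ge c_1J|\eta|^2,\qquad \|B_\eta-M_\eta\|_\HS\le\tfrac1{10}\|M_\eta\|_\HS .
$$

Let $\eta$ be a standard Gaussian vector in $F$, and let $\eta'$ be the nearest point to it in the cube $[-\log\La,\log\La]^\JJ$. The function $|\eta-\eta'|$ is $1$-Lipschitz and has mean $o(1)$. By Gaussian concentration, with probability at least $1-e^{-cJ}$,
$$
\|M_\eta\|_\HS\ge cJ,\qquad \|M_\eta-M_{\eta'}\|_\HS\le\tfrac1{10}\|M_\eta\|_\HS .
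$$
Moreover, $\sqrt J\,\|M_{\eta'}\|\le C\sqrt{JL}\log\La=o(J)$. On this event, the Hilbert--Schmidt distance from $B_\eta$ to the forms of rank at most $J$ is therefore at least $cJ/2$. As $\dim\PP\le CJ^2$, the form $B_\eta$ has at least $J$ singular values not smaller than a constant $c'>0$.

Let $X'$ be the polynomial part of \eqref{E:Taylor}. The characteristic function of a quadratic polynomial in Gaussian variables has a bound that is independent of the affine part, and we get
\begin{align*}
{\mathbb P}\{|X'|\le\delta^2\}&\le2\,\E_P\exp(-|X'|^2/2\delta^4)=2\,\E_\eta\E_P\exp(i\eta\cdot X'/\delta^2)\\
&\le2\,\E_\eta\det({\rm Id}+4B_\eta^2)^{-1/4}\le Ce^{-cJ}.
\end{align*}
Here, after the first inequality, $X'$ is replaced by its projection onto $F$.

Approximate $\sigma+u$ by its Taylor polynomial of degree $l_*$, and recall that $\zeta$ and $\psi$ lie in spaces of dimension at most $CL$. We see that $\cal F$ has a $\delta^3$-net with at most $\exp(CL\log^2\La)=e^{o(J)}$ points. For fixed $\mu$, the vector $X$ is $C\La$-Lipschitz in $(\tilde u,\zeta,\psi)\in L^1\times L^2\times L^2$. So \eqref{E:X} fails with probability at most $Ce^{-cJ}$, and the Borel--Cantelli lemma applies.

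\medskip\textbf{Step 5. Return to the symbol.} By \eqref{E:X} and Step 2, the original kernel satisfies $|\iint\Phi_jK|\ge\delta^2\La^{-2}$ for some $j$. Since $K$ is antisymmetric,
$$
\iint\Phi_jK=\int_{|t|\le\La^{-1/2}}\int_0^\infty K(t,t-r)e^{-\sqrt\La\,r}\Psi_t(r)\dd r\dd t,
$$
where $\Psi_t(r)=e^{\sqrt\La\,r}(\Phi_j(t,t-r)-\Phi_j(t-r,t))$. This function is supported in $|r|\le1/J$, and its derivatives of order $l\le l_*$ are at most $\La^2(CJ^2)^l$. Apply Plancherel's formula in $r$. The frequencies $|\omega|\ge\La^\alpha J^2=\La^{1+5\alpha}$ contribute $O(\delta^4)$. Hence
$$
|a(t,\gamma_0)|\ge\delta^3\quad\text{for some }|t|\le\La^{-1/2},\quad \gamma_0=\sqrt\La+i\omega,\quad|\omega|\le\La^{1+5\alpha}.
$$

By \eqref{E:a}, $|a(t,\cdot)|\le C$ in the half-plane $\Re\gamma>1$. The map $w=(\gamma-1-\La)/(\gamma-1+\La)$ sends it to the unit disc. It sends $[\La,2\La]$ to a segment of length at least $\frac14$ in $\{|w|\le\frac12\}$. By comparison with $\log(1/|w|)$, the harmonic measure of this segment at the image $w_0$ of $\gamma_0$ is at least
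$$
c(1-|w_0|^2)\ge c\La^{-1/2-10\alpha}.
$$
The two-constants theorem yields
$$
\max_{\La\le\gamma\le2\La}|a(t,\gamma)|\ge\exp(-C\La^{1/2+10\alpha}\log^2\La).
$$
This proves Proposition \ref{P:symbol} with $\theta_*=\frac12+11\alpha$.

\subsection{Proof of Lemma \ref{L:HS}}\label{S:HS}

For $j\in\JJ$, inequality \eqref{E:cluster} and the rapid decay of $\hat\varrho$ give
\begin{equation}\label{E:Rj}
\sum_k\hat\varrho(\nu_k/J-j)(1+\nu_k)^pg_k(x)^2\le CJ^{1+2p},\qquad p=0,1 .
\end{equation}
Also $\sum_j\hat\varrho(\cdot-j)\le C$. The bound on the operator norm of $M_\eta$ follows at once. By the Cauchy--Schwarz inequality,
$$
\|M_\eta\|_\HS^2\le C\int\varphi^2\sum_k\Big(\sum_j\eta_j\hat\varrho(\nu_k/J-j)\Big)^2g_k^2\dd x\le CJ|\eta|^2 .
$$
It remains to prove the lower bound. The difficulty is that $\varphi$ may be concentrated near $\partial D$, where $g_1$ vanishes.

\medskip\textbf{Step 1.} We show that, with $g_1$ and $\varphi$ acting by multiplication,
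\begin{equation}\label{E:low}
\sum_{j\in\JJ}\|g_1R_j\varphi\|_\HS^2\ge cJ^2 .
\end{equation}
Let $w=e^{-irA_0}f$ and $Y(r)=\int g_1|w|^2\dd x$. For finite combinations of eigenfunctions, integration by parts gives the virial identities (cf. \cite{PV})
\begin{align*}
Y'&=2\int\nabla g_1\cdot\Im(\bar w\nabla w),\\
Y''&=\int\big(4\nabla^2g_1(\nabla w,\nabla\bar w)-(\Delta^2g_1+2\nabla g_1\cdot\nabla V)|w|^2\big)-2\int_{\partial D}\partial_ng_1|\partial_nw|^2 ,
\end{align*}
where $n$ is the outer normal. As $\partial_ng_1\le0$, we obtain by density
\begin{equation}\label{E:vir}
Y(r)\ge Y(0)+rY'(0)-Cr^2\|f\|_{H^1}^2,\qquad f\in H_0^1,\ r\in\R .
\end{equation}

By Hopf's lemma, there are finitely many smooth functions $0\le\omega\le1$ with $\sum\omega^2\ge1$ on $\overline D$, each with an associated open cone, such that on $\overline D\cap\mathop{\rm supp}\omega$ either $g_1\ge c$, or $k\cdot\nabla g_1\ge c|k|$ for all $k$ in the cone. Choose $\omega$ with $\|\omega\varphi\|\ge c$. There are at least $cJ^2$ points $k\in\Z^2$ in its cone with $2J^2\le|k|^2\le3J^2$. For each of them, take $f=f_k=\omega\varphi e^{ik\cdot x}$.

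Then $\|f\|_{H^1}\le CJ$, and either $Y(0)\ge c$ or $Y'(0)\ge cJ$. By \eqref{E:vir}, $\|g_1w(r)\|\ge Y(r)\ge c$ on an interval of length $c/J$ on which $\varrho(Jr)\ge c$. Parseval's identity gives
$$
\sum_{j\in\Z}\|g_1R_jf\|^2=2\pi J\int\varrho(Jr)^2\|g_1w(r)\|^2\dd r\ge c .
$$
Since $\|(A_0-|k|^2)f\|\le CJ\sqrt\La=o(J^2)$, the indices $j\notin\JJ$ contribute $o(1)$. Summing over $k$ and using the orthogonality of the exponentials, we get \eqref{E:low}.

\medskip\textbf{Step 2.} The form $2M_j$ is the restriction to $\PP$ of the form with kernel
$$
S_j(x,y)=R_j(x,y)\big(g_1(x)\varphi(y)+\varphi(x)g_1(y)\big).
$$
Since $R_j\ge0$, its two terms do not cancel:
$$
\|S_j\|_{L^2}^2=2\|g_1R_j\varphi\|_\HS^2+2\|R_j^{1/2}g_1\varphi R_j^{1/2}\|_\HS^2 .
$$
Thus $\sum_{j\in\JJ}\|S_j\|_{L^2}^2\ge cJ^2$.

On the other hand, $S_j\in H_0^1(D\times D)$. The identity
$$
\|\nabla(\varphi g_k)\|^2=\int|\nabla\varphi|^2g_k^2-\int\varphi^2g_k\Delta g_k
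$$
and \eqref{E:Rj} give
$$
\|\nabla S_j\|_{L^2}^2\le C\sum_k\hat\varrho(\nu_k/J-j)^2\int\big((1+\nu_k)\varphi^2+|\nabla\varphi|^2\big)g_k^2\le CJ^3 .
$$
Extend $S_j$ by zero and expand it in a Fourier series. The frequencies larger than $C_1J$ in $x$ or in $y$ contribute at most $CJ^2/C_1^2$ to $\sum_{j\in\JJ}\|S_j\|_{L^2}^2$. A large $C_1$ gives the required lower bound.

\end{document}
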